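# The Euler limit of a gas with local random collisions and unbounded velocities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the full compressible Euler equations, in every dimension $d\ge2$, from a gas of particles that move freely and undergo conservative random collisions of finite range. The density is fixed, the kinetic energy is $|v|^2/2$, and no bound on velocities or their moments is assumed along the evolution. Convergence holds in relative entropy, at a polynomial rate, for as long as the Euler solution is smooth. This solves the large-velocity problem left open by Olla, Varadhan and Yau in the case of a gas without pair potential.

## 1. Introduction

### 1.1 The problem and previous results

Olla, Varadhan and Yau [OVY] derived the Euler equations from Hamiltonian particles with a weak conservative noise, using Yau's relative entropy method [Y]. A 2026 survey [PS] still cites this as the only complete result for the direct hydrodynamic scaling.

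That theorem excludes the physical kinetic energy: $|v|^2/2$ must be replaced by a function with bounded gradient, so that speeds are bounded. The reason is that the energy current contains $v|v|^2$. This has no exponential moment under a Maxwellian, so relative entropy does not control it. The obstruction comes from free transport and is present even when the pair potential vanishes.

The other results I know avoid this obstruction or assume it away.

- Nachtergaele and Yau [NY] treat quadratic kinetic energy for quantum dynamics, assuming a high-momentum cutoff along the evolution.
- Braxmeier-Even and Olla [BO] treat oscillator chains, whose energy current has no cubic convective term. Simon [Si] controls large energies in a harmonic chain through its Gaussian structure.
- Lachowicz and Pulvirenti [LaP], for stochastic particles, and Deng, Hani and Ma [DHM], for dilute hard spheres, reach Euler through the Boltzmann equation. Their scalings are kinetic, not the hydrodynamic scaling at fixed density.
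- Even for the BGK equation, the recent relative entropy proof of the Euler limit [A] assumes uniform sixth moments and uniform bounds on the macroscopic fields.

### 1.2 Model and result

Let $d\ge2$ and let $L$ be a large integer. Put $N=L^d$, $\mathbb T_L=(\mathbb R/L\mathbb Z)^d$ and $\mathbb X=\mathbb T_L\times\mathbb R^d$. A configuration $\xi$ is a finite set of particles $z=(x,v)\in\mathbb X$. Between collisions they follow the free flow $S_t(x,v)=(x+tv,v)$.

Collisions occur at the points $(t,y)$ of a Poisson process of intensity $\lambda\,dt\,dy$. If the open unit ball $B_y$ centred at $y$ contains $n\ge2$ particles, their velocities $(v_1,\dots,v_n)$ are replaced by $O(v_1,\dots,v_n)$. The map $O$ is drawn independently from a law $\kappa_n$ on the orthogonal maps of $(\mathbb R^d)^n$ that fix every vector $(a,\dots,a)$. Thus momentum and energy are conserved. We assume:

- **(K1)** $\kappa_n$ is invariant under relabelling the particles.
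- **(K2)** $\kappa_2$ is the Haar measure, so a two-body collision makes the direction of $v_1-v_2$ uniform.

Examples include complete thermalization in the ball (every $\kappa_n$ is Haar), a Kac collision of one random pair in the ball, and a continuous-time version of the stochastic rotation dynamics of [MK].

Fix $\beta\in(0,1]$ and assume $L^{\beta-1}\le\lambda\le1$. The Knudsen number is $\varepsilon=1/(\lambda L)$. The choice $\lambda=1$ is the pure hyperbolic scaling of a fixed dynamics, and $\lambda\to0$ is a weak-noise regime.

Let $(\rho,u,\theta)\in C^2([0,T]\times\mathbb T_1)$, with $\rho,\theta>0$, solve
$$
\partial_t\rho+\nabla\!\cdot(\rho u)=0,\qquad
(\partial_t+u\cdot\nabla)u+\frac{\nabla(\rho\theta)}{\rho}=0,\qquad
(\partial_t+u\cdot\nabla)\theta+\frac2d\,\theta\,\nabla\!\cdot u=0. \tag{1.1}
$$
Let $M_{u,\theta}$ be the Gaussian density with mean $u$ and covariance $\theta I$. Set
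$$m_t(x,v)=(\rho M_{u,\theta})(t/L,x/L,v).$$
Write $P_m$ for the law of the Poisson process of intensity $m$, and $H(\mu|m)$ for the relative entropy of $\mu$ with respect to $P_m$.

The initial law $\mu_0$ is either $P_{m_0}$, or the law of $\lfloor\int m_0\rfloor$ independent particles with density $m_0/\int m_0$. Let $\bar\mu_t$ be the law of the configuration $\xi_t$ at time $t$.

**Theorem 1.** *For every $0<\alpha<1/(4d+6)$ there is a constant $C$, depending only on $\alpha,\beta,d,T$ and the Euler solution, such that for all large $L$*
$$\sup_{0\le t\le TL}\ \frac1N\,H(\bar\mu_t|m_t)\le C\varepsilon^{\alpha}. \tag{1.2}$$
*Consequently, for $t\le T$ and every measurable $\phi$ with $|\phi(x,v)|\le1+|v|^2$,*
$$E\,\Big|\frac1N\sum_{(x,v)\in\xi_{Lt}}\phi(x/L,v)-\iint\phi\,(\rho M_{u,\theta})(t)\,dx\,dv\Big|\le C\varepsilon^{\alpha/2}. \tag{1.3}$$

In particular, the empirical mass, momentum and energy converge to the Euler solution. To my knowledge, this is the first unconditional derivation of (1.1) from a continuum particle system at fixed density with the physical kinetic energy. It also gives a rate, which [OVY] does not.

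The theorem does not contain [OVY], which allows a pair potential and more general initial laws. The large-velocity problem with a pair potential remains open.

### 1.3 Method

The starting point is the idea of Buttà, Hauray and Pulvirenti [BHP]: two locally thermalizing systems can be compared path by path if they share their clocks and their thermalization noise is matched. They use this to derive the BGK equation. We apply it to two nearby copies of the gas, and deduce that a particle carries only $O(\log L)$ units of information (Section 3).

Next, we weight the relative entropy by the temperature (Section 4). The coefficient of $|v|^2$ in $\theta\log m$ is constant, so the cubic current disappears. For PDEs this device goes back to Dafermos [D]; see also [FN]. For the law of a particle system, we define the weighted entropy through the marginals on the level sets of $\theta$. The price is a flux of information across those level sets, and the coupling bound controls it.

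It remains to estimate a truncated current (Section 5). After averaging along the free flow, each particle has little influence on any other. We can then compare with independent particles, as in the mean-field setting of [BHP]. The fact that free motion produces Poisson statistics goes back to work such as [K].

The resulting Gronwall constant is $o(\log L)$, while all errors are negative powers of $L$.

## 2. Notation and first estimates

From now on, $\rho,u,\theta$ and their macroscopic gradients are evaluated at $(t/L,x/L)$. Times lie in $[0,TL]$ and $L$ is large. Constants $C$ depend only on $d,\beta,T$ and the solution. Fix $c_0\in(0,1/8]$ with $m_t\le Ce^{-2c_0|v|^2}$, and set
$$\ell=\log L,\quad R=\ell^{0.51},\quad R_1=\ell^{0.3},\quad \gamma=\ell^{-0.98},\quad Q=L^{1/4},\quad \tau=\varepsilon^{-1/(2d+3)}.$$
Gaussian tails beyond $R$ are smaller than every power of $1/L$. Also $L^{\beta/(2d+3)}\le\tau\le L^{1/7}$.

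We write $|\xi|$ for the number of particles, $\xi_A=\xi\cap A$, and $\xi(\phi)=\sum_{z\in\xi}\phi(z)$. A subset of $\mathbb T_L$ is identified with its product with $\mathbb R^d$. Expectation under $\mu$ is $\mu(\cdot)$, and $\|\cdot\|$ is the $L^1$ (total variation) norm. Put $D_z\Phi(\xi)=\Phi(\xi+z)-\Phi(\xi)$.

We use the entropy inequality
$$\mu(\Phi)\le a^{-1}\big(H(\mu|m)+\log P_m(e^{a\Phi})\big),\qquad a>0,$$
and these standard facts about Poisson processes [LP]:

- $\log P_m(e^{\xi(\phi)})=\int(e^\phi-1)m$, and $\|P_m-P_{m'}\|\le2\|m-m'\|$.
- Mecke's formula: $P_m\big(\sum_{z\in\xi}\phi(z,\xi-z)\big)=\int P_m(\phi(z,\cdot))\,m\,dz$.
- The Poincaré inequality: $\operatorname{Var}_{P_m}\Phi\le\int P_m(|D_z\Phi|^2)\,m\,dz$.
- $\frac{d}{da}P_{am}(\Phi)=\int P_{am}(D_z\Phi)\,m\,dz$ when $D\Phi$ is bounded.

Define
$$Z_y=\sum_{z\in\xi_{B_y}}(\ell+|v|^2).$$
A collision at $y$ conserves $Z_y$.

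**Lemma 2.** *If $\mu$ has intensity $f$, then*
$$\int_{|v|>R}|v|^2f\le CH(\mu|m_t)+1,\qquad \int\mu\big((Z_y-Q)_+\big)\,dy\le CH(\mu|m_t)+1.$$

*Proof.* The first bound is the entropy inequality with $a=c_0$. For the second, note that
$$P_{m_t}\big(e^{c_0(Z_y-Q)_+}\big)\le1+\exp\big(-c_0L^{1/4}+CL^{c_0}\big).$$
On a lattice of spacing $L/\lfloor L/2\rfloor\in[2,3]$, the variables $Z_y$ are independent under $P_{m_t}$. Apply the entropy inequality to the sum of $(Z_y-Q)_+$ over this lattice, then integrate over its translates. ∎

**Conditioning on the clocks.** We realize the process with a Poisson set $\omega$ of *rings* $(t,y)$ of intensity $2\lambda$. At each ring the collision is performed with probability $1/2$. Thus the kernel of a ring is $K_y=\frac12(I+\tilde K_y)$, where $\tilde K_y$ is the collision kernel.

Let $\mu_t$ be the law of $\xi_t$ given $\omega$, and let $\mathbb E$ average over $\omega$. Then $\mu_t$ is transported freely between rings, $\mu_t=\mu_{t-}K_y$ at a ring, and $\bar\mu_t=\mathbb E\mu_t$. We use the compensation formula
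$$\mathbb E\sum_{(s,y)\in\omega,\ s\le t}X(s,y,\mu_{s-})=2\lambda\,\mathbb E\int_0^t\!\!\int X(s,y,\mu_s)\,dy\,ds. \tag{2.1}$$

Let $M=M_{0,1}$ and $\pi=P_M$. Free flow and collisions preserve both $\pi$ and $W=\xi(1+|v|^2)$. Both initial laws satisfy $\mu_0\le C\sqrt N\,P_{m_0}$ and $\mu_0(W^k)\le C_kN^k$. Hence, for every $\omega$,
$$\mu_t(W^k)\le C_kN^k,\qquad h_t:=\frac{d\mu_t}{d\pi}\le e^{C(N+W)}. \tag{2.2}$$
In particular, all entropies below are finite. Set
$$\mathsf H(t)=\mathbb E H(\mu_t|m_t),\qquad \Delta_y(\mu)=\|\mu K_y-\mu\|,\qquad \mathsf D(t)=\mathbb E\int\Delta_y(\mu_t)\,dy.$$
By convexity, $H(\bar\mu_t|m_t)\le\mathsf H(t)$. Also $\mathsf H(t)\le CN$ and $\mathsf H(0)\le C\ell$.

**Lemma 3.** $\displaystyle\int_0^{TL}\mathsf D(t)\,dt\le CNL\sqrt\varepsilon.$

*Proof.* Since $H(\mu\tilde K_y|M)\le H(\mu|M)$, a ring lowers $H(\cdot|M)$ by at least
$$\tfrac12H(\mu|M)+\tfrac12H(\mu\tilde K_y|M)-H(\mu K_y|M).$$
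This is the average of the relative entropies of $\mu$ and $\mu\tilde K_y$ with respect to their midpoint $\mu K_y$. By Pinsker's inequality it is at least $\frac12\Delta_y(\mu)^2$.

Free flow preserves $H(\cdot|M)$, which is initially at most $CN$. Thus (2.1) gives $\lambda\,\mathbb E\iint\Delta_y(\mu_t)^2\,dy\,dt\le CN$. Apply Cauchy–Schwarz. ∎

## 3. The coupling and the information carried by a particle

Fix $t$. Let $J$ be the Janossy density of $\mu_t$, so that $\mu_t(\Phi)=\sum_n\frac1{n!}\int_{\mathbb X^n}\Phi J$. For a Borel set $A\subset\mathbb X$, the conditional Janossy density of $\xi_A$ given $\xi_{A^c}$ is
$$j_A(\xi)=J(\xi)\Big/\sum_{k\ge0}\frac1{k!}\int_{A^k}J(\xi_{A^c}+z_1+\dots+z_k)\,dz_1\cdots dz_k. \tag{3.1}$$
Note that $j_A\le1$ when $\xi_A=\emptyset$.

**Lemma 4.** *There are a constant $C_0$ and a random variable $b(\omega)\ge0$ with $\mathbb Eb\le CL^{-8d}$ such that, for all $t\le TL$ and all Borel sets $A$,*
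$$\mu_t\big(\log j_A>C_0\ell\,|\xi_A|\big)\le b.$$

*Proof.* Label the particles. Attach to each ring independent maps $O_k$, $k\ge2$, with laws $\frac12(\delta_I+\kappa_k)$. If the ball contains $k$ particles, apply $O_k$ to their velocities, listed by increasing label. Given $\omega$ and these maps, the evolution $\mathcal T_t$ is a bijection of each $\mathbb X^n$ that preserves Lebesgue measure. Therefore
$$J(\mathbf z)=E_O\,J_0(\mathcal T_t^{-1}\mathbf z),$$
where $E_O$ averages over the maps and $J_0$ is the initial Janossy density.

Call a trajectory *regular* if $W\le L^{d+1}$ and, at each ring $(s,y)$ with $s\le TL$, no particle is within $L^{-10d}$ of $\partial B_y$. Let $p(\omega)$ be the conditional probability that the trajectory is not regular. By (2.2) and the compensation formula,
$$\mathbb Ep\le\mu_0(W>L^{d+1})+CLN\,L^{-10d}\le CL^{-8d}.$$
Let $J'\le J$ be the function obtained by inserting the indicator of regularity in the formula for $J$. Both are symmetric, by (K1).

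*The coupling.* Partition $\mathbb X$ into cubes of side $\delta=L^{-12d}$. Write $\mathbf z'\sim\mathbf z$ if corresponding particles lie in the same cubes. Suppose $\mathbf z'\sim\mathbf z$ and that the trajectory through $\mathbf z$ at time $t$ is regular. Run both configurations backwards with the same rings and the same maps.

As long as each ring selects the same labels in both copies, the Euclidean distance between the two velocity vectors is constant, because the maps are orthogonal. This distance is at most $\sqrt{dn}\,\delta$. Corresponding particles therefore stay within
$$CL^{1+(d+1)/2}\,\delta<L^{-10d}$$
of each other. By regularity and induction over the rings, the selected labels always agree.

Since $|\nabla_{x,v}\log m_0|\le C(1+|v|^2)$, the ratio of the two initial densities is at most $\exp(CL^{-10d}W)\le2$. We conclude that
$$J(\mathbf z')\ge\tfrac12J'(\mathbf z)\qquad\text{whenever }\mathbf z'\sim\mathbf z.$$
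Let $\mathcal G=\{J'\ge J/2>0\}$. Then $\mu_t(\mathcal G^c)\le2p$. On $\mathcal G$ we have $|\xi|\le L^{d+1}$, and
$$J(\mathbf z')\ge\tfrac14J(\mathbf z)\qquad(\mathbf z\in\mathcal G,\ \mathbf z'\sim\mathbf z). \tag{3.2}$$

*The density bound.* Call a cube *thin* if $A$ fills less than a fraction $\delta$ of it. By (3.2), $J1_{\mathcal G}$ is at most four times the average of $J$ over the cube of any one particle. Hence the probability that $\xi\in\mathcal G$ and some particle of $\xi_A$ lies in a thin cube is at most $4\delta\,\mu_t(|\xi|)\le C\delta N$.

For any other $\xi\in\mathcal G$ with $k=|\xi_A|\ge1$, (3.1) and (3.2) give
$$j_A\le4\,k!\,\delta^{-(2d+1)k}\le e^{C_0\ell k}.$$
Take $b=2p+C\delta N$. ∎

Write $h=h_t$, and let $h_A$ be the density of the law of $\xi_A$ with respect to its law under $\pi$. Put
$$U_A=(\log j_A-C_0\ell|\xi_A|)_+.$$

**Corollary 5.** *For every Borel set $A$,*
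$$\mu_t(U_A)\le CN\min\{b,\ \mu_t(\xi_A\neq\emptyset)\}^{1/2}. \tag{3.3}$$
*There is a constant $C_1$ such that, if $A\subset B_y$ and $A_*\cap A=\emptyset$, then*
$$\mu_t\Big(\Big(\log\frac{h_{A\cup A_*}}{h_{A_*}}-C_1Q\Big)_+\Big)\le C\mu_t\big((Z_y-Q)_+\big)+CN\sqrt b+e^{-Q}. \tag{3.4}$$

*Proof.* We have
$$j_A=\frac{h}{h_{A^c}}\,e^{-\int_AM}\prod_{z\in\xi_A}M(v)\le\frac h{h_{A^c}}. \tag{3.5}$$
By (2.2) and $\mu_t(1/h_{A^c})\le1$, the $L^2(\mu_t)$ norm of $U_A$ is at most $CN$. Cauchy–Schwarz and Lemma 4 give (3.3).

For (3.4), write
$$\log(h_{A\cup A_*}/h_{A_*})=\log(h/h_{A^c})+X.$$
Integrating first over $\xi_A$ shows that
$$\mu_t(e^X)\le\pi\big(h_{A^c}\,h_{A\cup A_*}/h_{A_*}\big)\le1.$$
Hence $\mu_t((X-Q)_+)\le e^{-Q}$. By (3.5), $\log(h/h_{A^c})\le U_A+C(1+Z_y)$. The claim follows from subadditivity of the positive part. ∎

## 4. The temperature-weighted entropy

Let $H_A(\mu|m)$ be the relative entropy of the laws of $\xi_A$ under $\mu$ and $P_m$. For bounded measurable $w\ge0$ on $\mathbb X$, define
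$$\mathcal H_w(\mu|m)=\int_0^\infty H_{\{w>a\}}(\mu|m)\,da.$$

The set function $A\mapsto H_A$ is increasing and vanishes at $\emptyset$. It is also supermodular. Indeed, $H_{A\cup A'}+H_{A\cap A'}-H_A-H_{A'}$ is the mutual information of $\xi_{A\setminus A'}$ and $\xi_{A'\setminus A}$ given $\xi_{A\cap A'}$, which is nonnegative.

The functional $\mathcal H_w$ is the Choquet integral of $w$ against this set function. The Choquet integral of a finite, increasing, supermodular set function is superadditive [Sc]. Thus $\mathcal H_w$ is increasing in $w$, and
$$\mathcal H_{w+c}=\mathcal H_w+cH\quad(c\ge0\text{ constant}),\qquad \mathcal H_{w+w'}\ge\mathcal H_w+\mathcal H_{w'}. \tag{4.1}$$
If $\mu$ has intensity $f$, the formula for $dP_q/dP_m$ gives
$$\mathcal H_w(\mu|m)=\mathcal H_w(\mu|q)+\int w\Big(f\log\frac qm+m-q\Big). \tag{4.2}$$

Our main functional is
$$\mathcal E(t)=\mathcal H_{\theta(t)}(\mu_t|m_t).$$
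It lies between $(\min\theta)H(\mu_t|m_t)$ and $(\max\theta)H(\mu_t|m_t)$.

Let $\mathcal D=L(\partial_t+v\cdot\nabla_x)$, $V=(v-u)/\sqrt\theta$ and $\mathsf A(V)=V\otimes V-|V|^2I/d$. Substituting (1.1) gives the classical identity
$$g_t^0:=-\theta\,\mathcal D\log m_t=\mathsf a:\mathsf A(V)+\mathsf b\cdot V\,(|V|^2-d-2), \tag{4.3}$$
where $\mathsf a=-\theta\nabla u$ and $\mathsf b=-\theta\nabla\sqrt\theta$. In particular $\int g_t^0m_t\,dv=0$. Put $g_t=g_t^0\,1_{\{|v|\le R\}}$.

**Lemma 6 (free flight).** *On a time interval $[t_1,t_2]$ without rings,*
$$\mathcal E(t_2)-\mathcal E(t_1)\le\frac1L\int_{t_1}^{t_2}\Big[\mu_t(\xi(g_t))+CR\,H(\mu_t|m_t)+CNL^{-1/2}+CN^2b^{1/4}\Big]dt.$$

*Proof.* Fix $t$ and a small $s>0$. Write $\mu=\mu_t$, with intensity $f$, and put
$$m=m_t,\quad w=\theta(t),\quad m'=m_{t+s}\circ S_s,\quad w'=\theta(t+s)\circ S_s.$$
Since $S_s$ is a measure-preserving bijection, $\mathcal E(t+s)=\mathcal H_{w'}(\mu|m')$.

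Introduce the intensity
$$q=m\ \text{ on }\{|v|\le R\},\qquad q=L^{-1}|v|^{-d-3}\ \text{ on }\{|v|>R\}.$$
For large $L$ we have $q\ge m$, so (4.2) gives $H(\mu|q)\le H(\mu|m)+CN/L$. Again by (4.2), $\mathcal E(t+s)-\mathcal E(t)=\mathrm I+\mathrm{II}$, where
$$\mathrm I=\mathcal H_{w'}(\mu|q)-\mathcal H_w(\mu|q),$$
$$\mathrm{II}=\int\Big[(w'-w)(f\log q-q)-f(w'\log m'-w\log m)+w'm'-wm\Big].$$
We will use that, because $\ell\le R^2$,
$$|v|(\ell+\log|v|)\le CR|v|^2\qquad\text{for }|v|>R. \tag{4.4}$$

*Term II.* All moments of $f$ are bounded by (2.2), and $\int|v|^2q<\infty$. Taylor's formula gives
$$\mathrm{II}=\frac sL\int\Big[(f\log q-q)\mathcal D\theta-f\,\mathcal D(\theta\log m)+\mathcal D(\theta m)\Big]+O(s^2).$$
The constant in the remainder may depend on $L$, but not on $t$.

On $\{|v|\le R\}$ the integrand equals $(f-m)g_t^0$, and $|\int mg_t|\le1$. On $\{|v|>R\}$ we use
$$\theta\log m=\theta\log\big(\rho(2\pi\theta)^{-d/2}\big)-\tfrac12|v-u|^2.$$
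It follows that $|\mathcal D(\theta\log m)|\le C|v|^2$ there, with no cubic term. By (4.4) and Lemma 2,
$$\mathrm{II}\le\frac sL\Big[\mu(\xi(g_t))+CR\,H(\mu|m)+CNL^{-1/2}\Big]+O(s^2).$$

*Term I.* Here entropies without arguments are those of $\mu$ relative to $q$. We have $w'\le w+\eta(1+|v|)$ with $\eta=Cs/L$, and $w'\le\bar\theta:=\max\theta$. Hence
$$w'\le w+2\eta R+\psi,\qquad \psi=\min\{\eta(|v|-R)_+,\ \bar\theta\}.$$
By (4.1), $\mathcal H_{w+\psi}+\mathcal H_{\bar\theta-\psi}\le\mathcal H_w+\bar\theta H$. With $A_r=\{|v|\ge r\}$, this yields
$$\mathrm I\le2\eta RH+\int_0^{\bar\theta}\big(H-H_{\{\psi<a\}}\big)\,da\le2\eta RH+\eta\int_R^\infty\big(H-H_{A_r^c}\big)\,dr.$$
By the chain rule for entropy,
$$
\begin{aligned}
H-H_{A_r^c}&=\mu(\log j_{A_r})+\int_{A_r}(q-f\log q)\\
&\le C\int_{A_r}(\ell+\log|v|)f+\int_{A_r}q+\mu(U_{A_r}).
\end{aligned}
$$
Moreover $\mu(\xi_{A_r}\ne\emptyset)\le\mu(W\ge r^2)\le CN^4r^{-8}$, so (3.3) gives $\mu(U_{A_r})\le CN^2b^{1/4}r^{-2}$. Integrating in $r$ and using (4.4) and Lemma 2,
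$$\mathrm I\le\frac{Cs}L\Big[R\,H(\mu|m)+NL^{-1/2}+N^2b^{1/4}\Big].$$

Finally, sum over a partition of $[t_1,t_2]$ and let its mesh tend to zero. The Riemann sums converge because $\mu_t(\xi(g_t))$ and $H(\mu_t|m_t)$ are continuous between rings. For the latter, use (4.2) with $w=1$ and $q=M$. ∎

**Lemma 7 (collisions).** *At a ring $(t,y)$, with $\mu=\mu_{t-}$,*
$$\mathcal E(t)-\mathcal E(t-)\le\frac CL\Big[Q\,\Delta_y(\mu)+Q^{-1}+\mu\big((Z_y-Q)_+\big)+N\sqrt b\Big].$$

*Proof.* Put $\mu'=\mu K_y$ and $\Delta=\Delta_y(\mu)$. The variable $Z_y$ has the same law under $\mu$ and $\mu'$. Apply (4.2) with $q=M$.

*The linear term.* We have
$$\theta\log(M/m_t)=a_0(x)+a_1(x)\cdot v+a_2(x)|v|^2,$$
with coefficients that are $C/L$-Lipschitz. By the conservation laws, the integral in (4.2) changes by $(\mu'-\mu)(\phi)$, where
$$\phi=\sum_{z\in\xi_{B_y}}\Big[(a_1(x)-a_1(y))\cdot v+(a_2(x)-a_2(y))|v|^2\Big].$$
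Since $|\phi|\le CZ_y/L$, truncating $\phi$ at level $CQ/L$ bounds this change by $\frac CL\big[Q\Delta+\mu((Z_y-Q)_+)\big]$.

*The level sets.* Let $E=\{\theta(t)>a\}$. If $B_y\cap E=\emptyset$, then $H_E(\cdot|M)$ is unchanged. If $B_y\subset E$, it does not increase, since $K_y$ acts on $\xi_E$ and preserves its law under $\pi$. The remaining levels $a$ lie in an interval of length $C/L$.

For such a level put $A=E\cap B_y$ and $A_*=E\setminus B_y$. The collision does not change the law of $\xi_{A_*}$. Let $\sigma$ be the product of this law and the law of $\xi_A$ under $\pi$. Let $r,r'$ be the densities, with respect to $\sigma$, of the laws of $\xi_E$ under $\mu,\mu'$. Then $\int|r'-r|\,d\sigma\le\Delta$ and
$$H_E(\mu'|M)-H_E(\mu|M)=\int(r'\log r'-r\log r)\,d\sigma.$$

For all $r,r',c\ge0$,
$$r'\log r'-r\log r\le(1+c)|r'-r|+2|r'-r|^{1/2}+r'(\log r'-c)_+.$$
If $r'\ge r$, this follows from convexity. If $r'<r$, integrate $-1-\log x\le x^{-1/2}$ over $[r',r]$.

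Take $c=C_1Q$ and integrate against $\sigma$. The middle term contributes at most $2\sqrt\Delta\le Q\Delta+Q^{-1}$. The last term is bounded by (3.4), because $\mu'=\mu_t$ and $r'=h_{A\cup A_*}/h_{A_*}$. Integrating over the levels completes the proof. ∎

We now add Lemmas 6 and 7 and take expectations. Use (2.1) for the first three terms in Lemma 7.

- The term $Q\Delta_y$ contributes at most $C\lambda QN\sqrt\varepsilon\le CNL^{-1/4}$, by Lemma 3.
- The term $Q^{-1}$ contributes at most $CNL^{-1/4}$.
- The term containing $Z_y$ is bounded by Lemma 2.
- The terms containing $b$ contribute at most $C$. Indeed, $\mathbb Eb\le CN^{-8}$, and the number of rings has $L^2$ norm at most $CLN$.

Therefore
$$(\min\theta)\,\mathsf H(t)\le\frac1L\int_0^t\Big[\bar\mu_s(\xi(g_s))+CR\,\mathsf H(s)\Big]ds+CNL^{-1/4}. \tag{4.5}$$

## 5. The truncated current

### 5.1 A two-particle corrector

Let $c_d$ be the volume of the unit ball. For fixed $(s,y)$, freeze $\rho,u,\theta,\mathsf a,\mathsf b$ at that point and define
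$$k_{s,y}(v_1,v_2)=\frac{e^{c_d\rho}}{c_d^2\rho}\Big[\mathsf a:\mathsf A(V_1-V_2)+\frac d{d-1}\,\mathsf b\cdot\mathsf A(V_1-V_2)(V_1+V_2)\Big]1_{\{|v_1|^2+|v_2|^2\le2R^2\}}.$$
This function is symmetric. It is bounded by $C(1+|v_1|^3+|v_2|^3)$ and by $CR^3$. By (K2), its average over a two-body collision is zero.

If $V_2$ is a standard Gaussian vector, then
$$E\,\mathsf A(V-V_2)=\mathsf A(V),\qquad E\,\mathsf A(V-V_2)(V+V_2)=\frac{d-1}d\,(|V|^2-d-2)V.$$
For $|v|\le R$, the cutoff in $k_{s,y}(v,v_2)$ affects only $|v_2|>R$. Comparing with (4.3),
$$c_d\rho\,e^{-c_d\rho}\int k_{s,y}(v,v_2)M_{u,\theta}(v_2)\,dv_2=\frac{g_s(y,v)}{c_d}+O(L^{-1})\qquad(|v|\le R). \tag{5.1}$$

Let $G^0_{s,y}(\xi)=k_{s,y}(v_1,v_2)$ if $B_y$ contains exactly two particles, with velocities $v_1,v_2$. Let $G^0_{s,y}=0$ otherwise. With $\mathbb X_R=\{|v|\le R\}$, set
$$G_{s,y}(\xi)=G^0_{s,y}(\xi_{\mathbb X_R}),\qquad \Gamma_s=\int G_{s,y}\,dy,\qquad F_s(\xi)=\xi(g_s)-\frac1\tau\int_0^\tau\Gamma_s(S_r\xi)\,dr.$$

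**Lemma 8.** *If $0\le r\le\tau$ and $s+\tau\le TL$, then*
$$|\bar\mu_s(\Gamma_s\circ S_r)|\le CR\big(\mathsf H(s+r)+1\big)+CR^3\,\mathsf D(s+r)+CR^3(R\tau)^d\int_s^{s+\tau}\mathsf D(t)\,dt.$$

*Proof.* We have $K_yG^0_{s,y}=\frac12G^0_{s,y}$, so $|\mu(G^0_{s,y})|\le CR^3\Delta_y(\mu)$ for every $\mu$. Also
$$\int|G_{s,y}-G^0_{s,y}|\,dy\le CR^3\,|\xi_{\{|v|>R\}}|\le CR\,\xi\big(|v|^21_{\{|v|>R\}}\big).$$
By Lemma 2, $|\bar\mu_{s+r}(\Gamma_s)|$ is bounded by the first two terms in the statement.

On $[s,s+r]$, the function $t\mapsto\mu_t(\Gamma_s\circ S_{s+r-t})$ is constant between rings. The observable $G_{s,y}\circ S_{s+r-t}$ depends only on particles within distance $1+R\tau$ of $y$. Hence the jump at a ring $(t,y')$ has size at most $CR^3(R\tau)^d\Delta_{y'}(\mu_{t-})$. Apply (2.1). ∎

### 5.2 Comparison with independent particles

**Lemma 9.** *Uniformly in $s$,*
$$\log P_{m_s}(e^{\gamma F_s})\le NL^{o(1)}\tau^{-1/2}.$$

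*Proof.* Drop the index $s$. Since $F$ depends only on $\xi_{\mathbb X_R}$, we work on $\mathbb X_R$. Write $P$ for the Poisson law of intensity $m$ on that set.

*Step 1: influence of a particle.* Let $\chi(z,z')$ be the fraction of times $r\in[0,\tau]$ at which the positions of $S_rz$ and $S_rz'$ are within distance $2$. Since $R\tau=o(L)$,
$$\int\chi(z,z')\,dx'=2^dc_d,\qquad \chi(z,z')\le\frac4{\tau|v-v'|}. \tag{5.2}$$
Define
$$Y(z,\xi)=\sum_{z'\in\xi,\ |v'|>R_1}\chi(z,z'),\qquad \Xi(z,\xi)=R_1^3+|v|^3+R^3\min\{1,Y(z,\xi)\}.$$

Adding $z$ affects $G_y\circ S_r$ only if $S_rz\in B_y$. The second difference in $z,z'$ also requires $S_rz'\in B_y$. Every particle in that ball is within distance $2$ of $S_rz$. Outside a fraction $\min\{1,Y(z,\xi)\}$ of the times $r$, all such particles of $\xi$ have speed at most $R_1$. The bounds on $k$ therefore give
$$|D_zF|\le C\,\Xi(z,\xi),\qquad |D_zD_{z'}F|\le CR^3\chi(z,z'),$$
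$$\int|D_zD_{z'}F|\,e^{-c_0|v'|^2}dz'\le C\,\Xi(z,\xi).$$
For the last bound, integrate over $z'$ at fixed $(r,y)$ first. Now set
$$\Psi(\xi)=\int_{\mathbb X_R}|D_zF(\xi)|\,e^{-c_0|v|^2}dz.$$
This is a bounded function, and
$$|D_z\Phi(\xi)|\le C\,\Xi(z,\xi)\le CR^3\qquad\text{for }\Phi\in\{F,\Psi\}. \tag{5.3}$$

*Step 2: estimates under $P$.* The configuration $S_r\xi$ is Poisson with intensity $m(x-rv,v)1_{\{|v|\le R\}}$. On $B_y\times\mathbb R^d$, this is within $C\tau/L$ in $L^1$ of the frozen intensity $m(y,v)$.

Under the frozen Poisson law, $G_y^0$ has mean zero, because that law is invariant under the collision at $y$. If a particle of velocity $v$ is added in $B_y$, the mean of $G_y^0$ becomes the left side of (5.1). Also $|g(y,v)-g(x,v)|\le CR^4\tau/L$ when $x+rv\in B_y$. Integrating over $y$ and $r$ gives
$$|P(D_zF)|\le CR^4\tau/L,\qquad |P(F)|\le CNR^3\tau/L.$$
By the Poincaré inequality, (5.2) and $d\ge2$,
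$$\operatorname{Var}_P(D_zF)\le CR^6\int\chi(z,z')^2m(z')\,dz'\le\frac{CR^6}\tau\int\frac{e^{-2c_0|v'|^2}}{|v-v'|}\,dv'\le\frac{CR^6}\tau.$$
Consequently
$$|P(F)|+P(\Psi)\le CNR^4\tau^{-1/2}. \tag{5.4}$$

*Step 3: interpolation.* Let $\hat P=e^{\gamma F}P/P(e^{\gamma F})$, and let $\zeta$ have law $\hat P$. For $p\in[0,1]$, form $\zeta^p$ by keeping each particle of $\zeta$ with probability $p$ and adding an independent Poisson process of intensity $(1-p)m$. Thus $\zeta^0$ has law $P$ and $\zeta^1=\zeta$.

Mecke's formula gives
$$E\sum_{z\in\zeta}\phi(z,\zeta-z)=E\int\phi(z,\zeta)\,e^{\gamma D_zF(\zeta)}\,m\,dz.$$
Differentiate $E\Phi(\zeta^p)$ in $p$. The thinning contributes $E\sum_{z\in\zeta}D_z\Phi((\zeta-z)^p)$, and the Poisson part contributes $-E\int D_z\Phi(\zeta^p)\,m\,dz$. Hence, for $\Phi\in\{F,\Psi\}$,
$$\hat P(\Phi)-P(\Phi)=\int_0^1E\int\big(e^{\gamma D_zF(\zeta)}-1\big)\,D_z\Phi(\zeta^p)\,m(z)\,dz\,dp. \tag{5.5}$$

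*Step 4: fast neighbours are rare.* Let $\Lambda=\exp(\gamma\sup|DF|)$. By (5.3), $\Lambda\le\exp(C\ell^{0.55})=L^{o(1)}$. Iterating Mecke's formula shows that the factorial moment measures of $\zeta$ are bounded by $(\Lambda m)^{\otimes n}$. Thus $\zeta^p$ has intensity at most $\Lambda m$, and
$$Ee^{\zeta^p(\phi)}\le\exp\Big(\Lambda\int(e^\phi-1)m\Big)\qquad(\phi\ge0).$$

Split $Y(z,\zeta^p)=Y_1+Y_2$, where $Y_1$ collects the particles with $|v'-v|\le\tau^{-1/2}$. By (5.2),
$$EY_1\le C\Lambda\tau^{-d/2}\le C\Lambda/\tau.$$
Each summand of $\sqrt\tau\,Y_2/4$ is at most $1$, so
$$Ee^{\sqrt\tau\,Y_2/4}\le\exp\big(C\sqrt\tau\,\Lambda e^{-c_0R_1^2}\big)\le\exp\big(\sqrt\tau/(16R^3)\big).$$
The last inequality uses $R_1^2=\ell^{0.6}\gg\ell^{0.55}$. Markov's inequality, applied to $Y_1$ and to $e^{\sqrt\tau Y_2/4}$, gives
$$\Pr\big(Y(z,\zeta^p)>R^{-3}\big)\le C\Lambda R^3/\tau \tag{5.6}$$
uniformly in $z$ and $p\in[0,1]$.

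*Step 5: contraction.* Suppose that $Y(z,\zeta)$ and $Y(z,\zeta^p)$ are both at most $R^{-3}$. Since $\gamma R_1^3\to0$ and $\gamma R\to0$, (5.3) gives
$$\gamma|D_zF(\zeta)|\le1+\tfrac12c_0|v|^2,\qquad |D_z\Phi(\zeta^p)|\le C(R_1^3+|v|^3).$$
The integrand in (5.5) is then at most $C\gamma R_1^3\,|D_zF(\zeta)|\,e^{-c_0|v|^2}$ in absolute value. In all other cases it is at most $C\Lambda R^3m(z)$. By (5.6),
$$|\hat P(\Phi)-P(\Phi)|\le C\gamma R_1^3\,\hat P(\Psi)+CN\Lambda^2R^6/\tau.$$

For large $L$, the factor $C\gamma R_1^3=C\ell^{-0.08}$ is at most $1/2$. Taking $\Phi=\Psi$ and using (5.4) gives $\hat P(\Psi)\le NL^{o(1)}\tau^{-1/2}$. Taking $\Phi=F$ then gives the same bound for $\hat P(F)$.

Finally, $\log P(e^{\gamma F})\le\gamma\hat P(F)$, because the difference is the relative entropy of $\hat P$ with respect to $P$. ∎

## 6. Proof of Theorem 1

The entropy inequality and Lemma 9 give
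$$\bar\mu_s(F_s)\le\gamma^{-1}\mathsf H(s)+NL^{o(1)}\tau^{-1/2}.$$
For $s\le t-\tau$, write
$$\xi(g_s)=F_s+\frac1\tau\int_0^\tau\Gamma_s\circ S_r\,dr$$
and apply Lemma 8. For the remaining $s\le t$, use $|\bar\mu_s(\xi(g_s))|\le CR^3N$. Together with Lemma 3, this gives
$$\frac1L\int_0^t\bar\mu_s(\xi(g_s))\,ds\le\frac{\gamma^{-1}+CR}L\int_0^t\mathsf H(s)\,ds+NL^{o(1)}\Big(\tau^{-1/2}+\frac\tau L+\tau^{d+1}\sqrt\varepsilon\Big).$$

By the choice of $\tau$,
$$\tau^{d+1}\sqrt\varepsilon=\tau^{-1/2}=\varepsilon^{1/(4d+6)},$$
and this quantity dominates both $\tau/L$ and $L^{-1/4}$. Inserting the bound into (4.5),
$$\mathsf H(t)\le\frac{C\ell^{0.98}}L\int_0^t\mathsf H(s)\,ds+NL^{o(1)}\varepsilon^{1/(4d+6)},\qquad t\le TL.$$
Gronwall's inequality costs a factor $\exp(CT\ell^{0.98})=L^{o(1)}$. Since $\varepsilon\le L^{-\beta}$, we obtain $\mathsf H(t)\le CN\varepsilon^\alpha$ for every $\alpha<1/(4d+6)$. This proves (1.2).

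For (1.3), let
$$X=\sum_{(x,v)\in\xi}\phi(x/L,v)-\int\phi(x/L,v)\,m_{Lt}.$$
For $0<a\le c_0$, the Poisson exponential formula gives $\log P_{m_{Lt}}(e^{a|X|})\le\log2+Ca^2N$. Apply the entropy inequality with $a=c_0\varepsilon^{\alpha/2}$ and use (1.2). ∎
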